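\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{mainresult}{Main Result}

\newcommand{\diff}{\,\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The \(L_p\) Petty Conjecture and Sharp Stability\\ for Petty's Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
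\noindent
We prove that ellipsoids are the only minimizers of
\(V_n(\Pi_pK)/V_n(K)^{(n-p)/p}\) when \(n\geq4\) and
\(1<p\leq\max\{2,cn/\log n\}\), and that they are not minimizers when
\(p>n+4\). For the classical projection body and every \(n\geq3\), we show
that the deficit in Petty's inequality is comparable to the isoperimetric
deficit in minimal surface position.
\end{abstract}

\section{Introduction}

Convex bodies are compact and have interior points. We write \(V_n\) for
volume, \(B^n\) for the Euclidean unit ball, \(\kappa_n=V_n(B^n)\), and
\(\sigma\) for the uniform probability measure on \(\Sph\). A body \(K\) has
support function \(h_K\), surface area measure \(S_K\), and volume radius
\(r(K)=(V_n(K)/\kappa_n)^{1/n}\). If \(p\geq1\) and the origin is interior to
\(K\), the \(L_p\) projection body \cite{LYZ00} is given by
\[
  h_{\Pi_pK}(v)^p=\frac1{m_p}\int_{\Sph}|\ip uv|^p\diff\mu_K(u),
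  \qquad
  \diff\mu_K=\frac{h_K^{1-p}\diff S_K}{n\kappa_n},
\]
where \(m_p=\int|\ip u{e_1}|^p\diff\sigma\). Thus \(\Pi_pB^n=B^n\), and
\(\kappa_{n-1}\Pi_1K\) is the classical projection body. The quotient
\[
  P_p(K)=\frac{r(\Pi_pK)}{r(K)^{(n-p)/p}}
\]
is \(\operatorname{GL}(n)\) invariant. Petty \cite{Pet71} conjectured that
\(P_1(K)\geq1\) for \(n\geq3\), with equality only for ellipsoids. The
analogue for \(p>1\) was studied by Wang and Leng \cite{WL08}.

\begin{conjecture}[\(L_p\) Petty conjecture]
If the origin is interior to the convex body \(K\subseteq\R^n\), then
\begin{equation}\label{conj}
  P_p(K)\geq1,
\end{equation}
with equality precisely for origin-centered ellipsoids.
\end{conjecture}

By the Blaschke--Santal\'o inequality, \eqref{conj} is stronger than the
\(L_p\) Petty projection inequality of Lutwak, Yang, and Zhang \cite{LYZ00},
which concerns the polar of \(\Pi_pK\). The two coincide for \(p=2\), because
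\(\Pi_2K\) is an ellipsoid. Some restriction on \(p\) is necessary: for
\(K=-K\), we have \(P_p(K)\to r(K)r(K^\circ)\) as \(p\to\infty\), and ellipsoids
\emph{maximize} this product. To our knowledge, \eqref{conj} has not been
proved for any exponent other than \(1\) and \(2\).

The case \(p=1\) was settled in 2026. Following local results of Saroglou and
Zvavitch \cite{SZ17} and Ivaki \cite{Iva18}, Chen, Feng, Li, Xi, and Xu
\cite{CFLXX26} proved it for \(n=3\), Mielke-Sulz \cite{MS26} for bodies of
revolution, and a preprint of OpenAI \cite{OAI26} for all bodies when
\(n\geq4\). All three include the equality cases. The question of stability
remains. To state our answer, let
\[
  \partial(K)=\min_{S\in\operatorname{SL}(n)}
  \frac{S_{SK}(\Sph)}{n\kappa_n\,r(K)^{n-1}}
\]
be the smallest isoperimetric ratio in the affine class of \(K\). It is at
least \(1\), with equality only for ellipsoids.

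\begin{mainresult}
\leavevmode
\begin{enumerate}
\item[(i)] There is an absolute constant \(c>0\) such that the \(L_p\) Petty
conjecture, including its equality cases, holds for \(n\geq4\) and
\(1<p\leq\max\{2,cn/\log n\}\).
\item[(ii)] For \(n\geq3\) and \(p>n+4\), inequality \eqref{conj} fails, even
for smooth origin-symmetric bodies of revolution.
\item[(iii)] For \(n\geq3\), there is \(c_n>0\) such that every convex body
\(K\subseteq\R^n\) satisfies
\begin{equation}\label{stab}
  c_n\bigl(\partial(K)-1\bigr)\leq P_1(K)-1\leq\partial(K)-1.
\end{equation}
\end{enumerate}
\end{mainresult}

The upper bound in \eqref{stab} is due to Giannopoulos and Papadimitrakis
\cite{GP99}. It shows that the new lower bound is optimal up to the value of
\(c_n\). Stability estimates for the isoperimetric inequality now carry over
to Petty's inequality. For example, \cite{FMP08} gives
\[
  P_1(K)-1\geq c_n'\min_E\left(\frac{V_n(K\triangle E)}{V_n(K)}\right)^2,
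\]
where \(E\) ranges over the ellipsoids with the volume of \(K\).

Parts (i) and (ii) locate the first exponent at which \eqref{conj} fails up to
a factor of order \(\log n\). We do not know whether the full range is
\(1\leq p\leq n+4\), and (i) does not cover \(n=3\). The constant \(c_n\) is
obtained by compactness.

Our proofs start from an odd vector field \(f\) on the sphere that is
dominated by \(\mu_K\). An integral transform \(Tf\), which extends the sign
tests of \cite{MS26,OAI26}, takes its values in \(\Pi_pK\). It preserves the
linear part of \(f\) and damps the other harmonics by a factor of order
\(p/n\). The main new step is an analytic inequality, proved by an entropy
argument, which bounds the volume of a symmetric convex body containing the
range of a perturbation of the identity. For large \(p\) we apply it twice:
in dual form to select \(f\), and directly to \(Tf\). This part is independent
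of the recent preprints. For \(1<p<2\), we adapt the argument of \cite{OAI26}
and use its norm estimate. For (iii), we use the results of
\cite{CFLXX26,OAI26} to reduce to bodies near the ball. There we tilt the
sign test towards the normals of \(K\), which recovers the isoperimetric
deficit.

\section{Notation and Preliminaries}

Let \(n\geq3\). Integrals with no indicated measure, the norms
\(\|\cdot\|_q\) and \(\|\cdot\|=\|\cdot\|_2\), and the inner product
\((\cdot,\cdot)\) refer to \(\sigma\). The letter \(u\) denotes both the
variable on \(\Sph\) and the identity field, and \(\nabla_S\) is the spherical
gradient. If \(g\) is a norm with unit ball \(M\), then
\(\|g\|_{-n}=(\int g^{-n})^{-1/n}=1/r(M)\). Almost everywhere on the sphere,
\(\nabla g=gu+\nabla_Sg\) and \(h_M(\nabla g)=1\). Standard facts on convex
bodies can be found in \cite{Sch14}.

Let \(\cH_k\) be the space of spherical harmonics of degree \(k\), and let
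\(\lambda_k=k(k+n-2)\). We write \(f_k\) for the component of \(f\) in
\(\cH_k\), taken coordinatewise for vector fields. For these,
\(f_1(u)=A(f)u\) with \(A(f)=n\int fu^T\). If \(Y\in\cH_\ell\) is identified
with its homogeneous harmonic extension, then
\(\|\nabla_SY\|^2=\lambda_\ell\|Y\|^2\) and
\begin{equation}\label{split}
  \nabla_SY=\nabla Y-\ell Yu,
  \qquad
  Yu=\frac{\nabla Y}{2\ell+n-2}+Y^+,
\end{equation}
where \(\nabla Y\) has degree \(\ell-1\) and \(Y^+\) has degree \(\ell+1\). We
also use the bound \(\|Y\|_4\leq3^{\ell/2}\|Y\|\) from \cite{Duo87}.

Let \(\cM_p\) be the set of Borel measures \(\mu\) on \(\R^n\) with
\(0<\int|\ip xv|^p\diff\mu(x)<\infty\) for all \(v\neq0\). For
\(\mu\in\cM_p\), define a convex body \(Z\mu\) and a number \(W(\mu)\) by
\[
  h_{Z\mu}(v)^p=\frac1{m_p}\int|\ip xv|^p\diff\mu(x),
  \qquad
  W(\mu)=\inf_M\frac{\|h_M\|_{L^p(\mu)}}{r(M)},
\]
where \(M\) ranges over the origin-symmetric convex bodies. The \(L_p\)
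Minkowski inequality \cite{Lut93} states that
\begin{equation}\label{mink}
  \int h_M^p\diff\mu_K\geq r(K)^{n-p}r(M)^p,
\end{equation}
with equality for \(M=K\) and, if \(p>1\), only for dilates of \(K\). Hence
\(W(\mu_K)\geq r(K)^{(n-p)/p}\). Since \(Z\mu_K=\Pi_pK\), it suffices for
\eqref{conj} to prove \(r(Z\mu)\geq W(\mu)\).

Let \(\cC(\mu)\) be the convex set of odd fields \(f\in L^p(\sigma;\R^n)\)
such that
\[
  \int\phi(f)^p\leq\int\phi^p\diff\mu
\]
for every norm \(\phi\), and hence for every seminorm. Replacing \(\mu\) by
its image under \(S\in\operatorname{GL}(n)\) replaces \(Z\mu\), \(\cC(\mu)\),
and \(W(\mu)\) by \(SZ\mu\), \(S\cC(\mu)\), and \(|\det S|^{1/n}W(\mu)\). Set
\[
  Tf(v)=\frac1{m_p}\int|\ip uv|^{p-1}\operatorname{sgn}\ip uv\,f(u)
  \diff\sigma(u).
\]
For \(f\in\cC(\mu)\), H\"older's inequality gives
\(\ip{Tf(v)}y\leq m_p^{-1/p}\|\ip fy\|_p\leq h_{Z\mu}(y)\) for all \(y\).
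Therefore
\begin{equation}\label{incl}
  Tf(v)\in Z\mu\qquad\text{for all }f\in\cC(\mu)\text{ and }v\in\Sph.
\end{equation}

For \(a\geq0\), the kernel \(\ip uv_+^a\) acts on \(\cH_k\) by a multiplier
proportional to \(1/\bigl(\Gamma(\frac{a-k}2+1)\Gamma(\frac{a+k+n}2)\bigr)\);
see \cite{Rub15}. Thus, for odd \(k\), the operator \(T\) multiplies
\(\cH_k\) by \(t_k\), where
\begin{equation}\label{tk}
  t_1=1,\qquad t_{k+2}=\frac{p-1-k}{p-1+k+n}\,t_k.
\end{equation}
Likewise, the kernel \(|\ip uv|^p/m_p\) multiplies \(\cH_4\) by
\(p(p-2)/((n+p)(n+p+2))\).

Finally, we repeatedly use the nonnegative function
\[
  \Phi(t)=t-1+\frac{t^{-n}-1}n,\qquad t>0,
\]
which satisfies \(\Phi(1)=\Phi'(1)=0\) and \(\Phi''(1)=n+1\).

\section{The Analytic Inequality}

In this section, \(C\) denotes absolute constants, \(G\) is a standard
Gaussian vector in \(\R^n\), and \(H(X|G)\) is the relative entropy of the law
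of \(X\) with respect to that of \(G\).

\begin{lemma}[Entropy estimate]\label{lem:entropy}
If \(g\) is a norm with \(\|g\|_{-n}=1\) and \(X\) is an integrable random
vector, then
\[
  \E g(X)\geq\E|X|-\frac{\E|G|}n\,H(X|G).
\]
\end{lemma}

\begin{proof}
Let \(\rho\) be the length of an independent standard Gaussian vector in
\(\R^{n+1}\). The density of \(\rho G\) is proportional to
\[
  \int_0^\infty e^{-t^2/2-|x|^2/(2t^2)}\diff t=\sqrt{\pi/2}\,e^{-|x|}.
\]
Hence \(\E\rho\,\E|G|=n\) and \(\E e^{|\rho G|-g(\rho G)}=\int g^{-n}=1\). The
Gibbs variational inequality and data processing give
\[
  \E\rho\;\E\bigl(|X|-g(X)\bigr)\leq H(\rho X|\rho G)\leq H(X|G).\qedhere
\]
\end{proof}

The next lemma is a discrete form of a martingale argument of Eldan,
Mikulincer, and Zhai \cite{EMZ20}.

\begin{lemma}[Delayed shifts]\label{lem:shift}
Let \(\Xi\colon\R^n\to\R^n\) be odd and Lipschitz, and put
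\(D=\E\sum_i|\partial_i\Xi(G)|^2\). For every integer \(J\geq1\), there is a
random vector \(X\), coupled with \(G\), such that
\[
  H(X|G)\leq JD,\qquad\E|G+\Xi(G)-X|^2\leq2^{-J}D.
\]
\end{lemma}

\begin{proof}
Write \(G=G_0+\dots+G_J\) with independent centered Gaussian summands of
covariance \(s_jI\), where \(s_j=2^{-j-1}\) for \(j<J\) and \(s_J=2^{-J}\).
Set
\[
  \Delta_j=\E[\Xi(G)\mid G_0,\dots,G_j]-\E[\Xi(G)\mid G_0,\dots,G_{j-1}].
\]
Since \(\E\Xi(G)=0\), these differences sum to \(\Xi(G)\). The Gaussian
Poincar\'e inequality in the variable \(G_j\), followed by Jensen's
inequality, gives \(\E|\Delta_j|^2\leq s_jD\).

Let \(X_0=G_0\) and \(X_j=G_j+\Delta_{j-1}\) for \(1\leq j\leq J\). Then
\(X=\sum_jX_j=G+\Xi(G)-\Delta_J\), which proves the second bound. The vectors
\(X_0,\dots,X_{j-1}\) determine \(G_0,\dots,G_{j-1}\). Conditionally on them,
\(X_j\) is therefore Gaussian with mean \(\Delta_{j-1}\) and covariance
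\(s_jI\). By data processing and the chain rule,
\[
  H(X|G)\leq\sum_{j=1}^J\frac{\E|\Delta_{j-1}|^2}{2s_j}\leq JD.\qedhere
\]
\end{proof}

Put \(w_k=k^2\min\{4^k,n^2\}\). For an odd field \(\xi\in L^2\), define
\[
  \cR(\xi)=\sum_{k\geq3}w_k\|\xi_k\|^2,
  \qquad
  \cN(\xi)=\sum_{k\geq3}w_k^{-1}\|\xi_k\|^2.
\]

\begin{proposition}[Analytic inequality]\label{prop:analytic}
There is an absolute constant \(C_0\geq1\) such that, with
\(\gamma=C_0\log n\),
\[
  \int g(u+\xi)\geq\|g\|_{-n}\bigl(1-\gamma\cR(\xi)\bigr)
\]
for every norm \(g\) and every odd field \(\xi\in L^2\) with \(\xi_1=0\).
\end{proposition}

\begin{proof}
\emph{Reductions.}
We may assume that \(\|g\|_{-n}=1\), that \(R=\cR(\xi)\leq1\), and, by
approximation, that \(\xi\) has finitely many nonzero components. Let \(e\)
maximize \(g\) on the sphere. Then \(g(y)\geq g(e)|\ip ye|\) for all \(y\).
Since \(\xi_1=0\),
\[
  \int g(u+\xi)\geq g(e)\int\ip{u+\xi}e\ip ue=\frac{g(e)}n.
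\]
We may therefore also assume that \(g\leq n\) on the sphere.

\emph{The case \(R\geq n^{-3}\).}
Let \(\Xi(x)=|x|\xi(x/|x|)\). In Lemma~\ref{lem:shift}, we have
\(D=\sum_k(1+\lambda_k)\|\xi_k\|^2\leq nR\). Take
\(J=\lceil6\log_2n\rceil\). The function \(\psi=g-|\cdot|\) is homogeneous and
\(2n\)-Lipschitz, so Lemmas~\ref{lem:entropy} and~\ref{lem:shift} give
\[
  \E|G|\int\psi(u+\xi)=\E\psi(G+\Xi(G))
  \geq-\E|G|\,JR-2n(2^{-J}nR)^{1/2}.
\]
Here \(2n(2^{-J}nR)^{1/2}\leq2R\) and \(\E|G|\geq1\). Since
\(\int|u+\xi|\geq(u+\xi,u)=1\), we obtain \(\int g(u+\xi)\geq1-(J+2)R\).

\emph{The case \(R<n^{-3}\).}
Integration by parts yields a smooth function \(\zeta\), depending linearly on
\(\xi\), with \((Y,\zeta)=(Yu+\nabla_SY,\xi)\) for all Lipschitz functions
\(Y\). Taking \(Y=1\) gives \(\int\zeta=0\). Taking \(Y\in\cH_\ell\) and using
\eqref{split} and \(1+\lambda_\ell\leq n\ell^2\), we get
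\begin{equation}\label{zeta}
  \|\zeta_\ell\|^2\leq n\ell^2\bigl(\|\xi_{\ell-1}\|^2+\|\xi_{\ell+1}\|^2\bigr),
  \qquad\ell\geq1.
\end{equation}
By convexity of \(g\) and \(\int g^{-n}=1\),
\begin{equation}\label{lin}
  \int g(u+\xi)\geq\int g+(\nabla g,\xi)
  =1+\int\bigl(\Phi(g)+(g-1)\zeta\bigr).
\end{equation}

Write \(\zeta=\zeta'+\zeta''\), where \(\zeta'\) comes from the components
\(\xi_k\) with \(2^k\leq n\) and \(\zeta''\) from the others. Apply
\eqref{zeta} to each part. Together with the \(L^4\) bound for harmonics and
the Cauchy--Schwarz inequality, this gives
\begin{equation}\label{zetas}
  \|\zeta\|^2\leq CnR,\qquad
  \|\zeta''\|^2\leq\frac{CR}n,\qquad
  \|\zeta'\|_4\leq C\sqrt n\sum_{2^k\leq n}3^{k/2}k\|\xi_k\|\leq C\sqrt{nR}.
\end{equation}

For \(|x|\leq1/2\), the minimum of \(\Phi(t)+(t-1)x\) over \(t>0\) equals
\[
  \frac{n+1}n(1+x)^{n/(n+1)}-1-x-\frac1n,
\]
which is at least \(-2x^2/n\) by Taylor's theorem. For \(|x|>1/2\) and
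\(0<t\leq n\), we have \(\Phi(t)+(t-1)x\geq-n|x|\). If moreover
\(x=x'+x''\), then \(|x|\leq128x'^4+8x''^2\), as one sees by considering the
summand of larger modulus. Thus \eqref{lin} and \eqref{zetas} give
\[
  \int g(u+\xi)\geq1-\frac2n\|\zeta\|^2-128n\|\zeta'\|_4^4-8n\|\zeta''\|^2
  \geq1-CR-Cn^3R^2\geq1-2CR.\qedhere
\]
\end{proof}

The logarithm cannot be removed from this proposition. For \(n=2m\), let \(g\)
have unit ball \(2^{-1/2}(B^m\times B^m)\), let
\(S=\operatorname{diag}(I_m,-I_m)\), and take
\(\xi=u/(n+2)-\frac12\ip{Su}uSu\). Then \(\xi_1=0\), \(\cR(\xi)=O(1/n)\), and
\(g(u+\xi)\leq1+2/n\), whereas \(\|g\|_{-n}=1+(\log n)/(2n)+O(1/n)\).

\section{Large Exponents}

Throughout this section, \(p\geq2\) and \(\mu\in\cM_p\). We first dualize the
analytic inequality.

\begin{lemma}[Dual form]\label{lem:dual}
For every odd field \(\xi\) with \(\xi_1=0\) and \(\cR(\xi)<\infty\), there is
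\(f\in\cC(\mu)\) with
\[
  (f,u+\xi)\geq W(\mu)\bigl(1-\gamma\cR(\xi)\bigr).
\]
\end{lemma}

\begin{proof}
We may assume that the right-hand side is positive, since \(0\in\cC(\mu)\).
Let \(\mathcal D\) be the closed convex set of odd \(f\in L^p\) that satisfy
the inequality. For a norm \(\phi\), put
\(I_\phi(f)=\int\phi(f)^p-\int\phi^p\diff\mu\).

First fix one norm \(\phi=h_M\), and let \(g\) be the norm with unit ball
\(M\). Choose an odd measurable field \(y\) with \(h_M(y)\leq1\) and
\(\ip y{u+\xi}=g(u+\xi)\). The field \(f=\|h_M\|_{L^p(\mu)}\,y\) satisfies
\(I_\phi(f)\leq0\), and it lies in \(\mathcal D\) by
Proposition~\ref{prop:analytic}.

Next, take norms \(\phi_1,\dots,\phi_m\) and \(\varepsilon>0\). Suppose that no
\(f\in\mathcal D\) satisfies \(I_{\phi_i}(f)\leq\varepsilon\) for all \(i\).
Since these functionals are convex, separation in \(\R^m\) yields weights
\(a_i\geq0\) of sum \(1\) with \(\sum_ia_iI_{\phi_i}\geq\varepsilon\) on
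\(\mathcal D\). This contradicts the preceding paragraph for the norm
\((\sum_ia_i\phi_i^p)^{1/p}\).

Thus the sets \(\{f\in\mathcal D:I_\phi(f)\leq\varepsilon\}\) have the finite
intersection property. They are closed, convex, and bounded in \(L^p\), hence
weakly compact. A common point belongs to \(\cC(\mu)\).
\end{proof}

We now choose the field and the coordinates together. The functional below is
a penalized version of the one in Lewis's lemma \cite{Lew79}.

\begin{lemma}[Normalization]\label{lem:normal}
After replacing \(\mu\) by an invertible linear image, there is an odd field
\(\eta\) with \(\eta_1=0\) such that
\[
  u+\eta\in\cC(\mu),\qquad W(\mu)\leq1-\frac{\cN(\eta)}{4\gamma}.
\]
\end{lemma}

\begin{proof}
\emph{A fixed point.}
Put \(\beta=1/(4\gamma)\). The set \(\cC=\cC(\mu)\) is weakly compact in
\(L^2\). It contains \(\varepsilon u\) for some \(\varepsilon>0\), because
every norm \(\phi\) dominates \((\max_{\Sph}\phi)|\ip\cdot e|\) for some unit
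vector \(e\). Let \(\cC_0\) consist of those \(f\in\cC\) for which \(A(f)\) is
symmetric and positive definite with \(\det A(f)\geq\varepsilon^n\). This set
is convex and weakly compact, so \(A(\cC_0)\) is a compact convex set of
matrices. For \(S\in A(\cC_0)\), define
\[
  J_S(f)=\frac1n\log|\det A(f)|-\beta\cN(S^{-1}f).
\]
On \(\cC_0\), this functional is strictly concave. Since \(w_k\to\infty\), it
is jointly continuous in \(S\) and \(f\) for the weak topology. Its unique
maximizer \(f_S\in\cC_0\) therefore depends continuously on \(S\). Brouwer's
theorem gives an \(S\) with \(A(f_S)=S\).

The field \(f_S\) maximizes \(J_S\) on all of \(\cC\). Indeed, precomposing
\(f\) with an orthogonal map preserves \(\cC\) and \(J_S\), and multiplies
\(A(f)\) on the right by that map. By polar decomposition, every \(f\) with
\(|\det A(f)|\geq\varepsilon^n\) can be moved into \(\cC_0\) in this way. All
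other fields satisfy \(J_S(f)<J_S(\varepsilon u)\).

\emph{First variation.}
Replace \(\mu\) by its image under \(S^{-1}\). Then \(J_I\) has a maximizer
\(u+\eta\) on \(\cC(\mu)\) with \(\eta_1=0\). Its derivative there is the
linear functional \(f\mapsto(f,u+\xi)\), where
\[
  \xi=-2\beta\sum_{k\geq3}w_k^{-1}\eta_k,
  \qquad
  \gamma\cR(\xi)=\beta\cN(\eta).
\]
By convexity of \(\cC(\mu)\),
\[
  0\leq\max_{f\in\cC(\mu)}(f,u+\xi)=(u+\eta,u+\xi)=1-2\beta\cN(\eta).
\]
In particular, \(1-\beta\cN(\eta)>0\). Lemma~\ref{lem:dual} now gives
\[
  W(\mu)\bigl(1-\beta\cN(\eta)\bigr)\leq1-2\beta\cN(\eta)
  \leq\bigl(1-\beta\cN(\eta)\bigr)^2.\qedhere
\]
\end{proof}

\begin{theorem}[Large exponents]\label{thm:large}
Let \(c=1/(1728C_0)\) and \(2\leq p\leq cn/\log n\). Then
\(r(Z\mu)\geq W(\mu)\) for all \(\mu\in\cM_p\). Equality implies that
\(Z\mu\) is an ellipsoid.
\end{theorem}

\begin{proof}
\emph{The multipliers.}
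The assumption on \(p\) implies \(p\leq n/45\) and \(\log_2n\leq n/45\). We
claim that \(w_k|t_k|\) is nonincreasing over odd \(k\geq3\). By \eqref{tk},
\[
  |t_{k+2}|\leq\frac{\max\{k,p\}}{k+p+n-1}\,|t_k|.
\]
If \(2^k<n\), this factor is at most \(1/45\), while
\(w_{k+2}/w_k\leq16\cdot25/9<45\). If \(2^k\geq n\), then
\(w_{k+2}/w_k\leq1+6/k\), and
\[
  \max\{k,p\}(1+6/k)\leq k+p-1+\max\{6,2p\}\leq k+p+n-1.
\]
This proves the claim. Hence
\(w_k|t_k|\leq w_3|t_3|\leq576p/n\leq1/(3\gamma)\) for all odd \(k\geq3\).

\emph{The volume estimate.}
Normalize \(\mu\) as in Lemma~\ref{lem:normal}, and let \(g\) be the norm with
unit ball \(Z\mu\). We have \(T(u+\eta)=u+T\eta\), \((T\eta)_1=0\), and
\(\cR(T\eta)\leq\cN(\eta)/(9\gamma^2)\). By \eqref{incl} and
Proposition~\ref{prop:analytic},
\[
  1\geq\int g(u+T\eta)
  \geq\frac1{r(Z\mu)}\left(1-\frac{\cN(\eta)}{9\gamma}\right).
\]
Consequently,
\[
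  r(Z\mu)-W(\mu)\geq\left(\frac14-\frac19\right)\frac{\cN(\eta)}\gamma\geq0.
\]
Equality forces \(\eta=0\). Then \(B^n\subseteq Z\mu\) by \eqref{incl}, while
\(r(Z\mu)=W(\mu)\leq1\). Thus \(Z\mu=B^n\).
\end{proof}

\section{Exponents Between One and Two}

In this section, \(1\leq p\leq2\) and \(s\in\{1,2\}\). With a norm \(g\) we
associate
\[
  F=g^s,\qquad f=g^{s-1}\nabla g=Fu+s^{-1}\nabla_SF.
\]
The next two lemmas extend constructions made in \cite{OAI26} for \(p=1\). The
variational problem is of the type used for the \(L_p\) dual Minkowski problem
\cite{HZ18}. Only even \(p\)-homogeneous functions are integrated against
\(\mu\), so we may regard \(\mu\) as a finite even measure on \(\Sph\).

\begin{lemma}[Representation]\label{lem:rep}
To each \(\mu\in\cM_p\) one can assign a norm \(g\) such that
\begin{equation}\label{rep}
  \int\Psi\diff\mu=\int\Psi(f)
\end{equation}
for all continuous even \(p\)-homogeneous functions \(\Psi\). This norm
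depends continuously on \(\mu\), is the Euclidean norm for \(\mu=\sigma\), and
satisfies
\begin{equation}\label{Wg}
  W(\mu)\leq\|g^{s-1}\|_p\|g\|_{-n}.
\end{equation}
Moreover, \(F_2=0\) after replacing \(\mu\) by a suitable invertible linear
image.
\end{lemma}

\begin{proof}
\emph{Existence and uniqueness.}
Let \(\chi(t)=\log t\) if \(s=1\) and \(\chi(t)=t^p/p\) if \(s=2\). Minimize
\[
  \frac1p\int h_M^p\diff\mu+\int\chi(g_M)
\]
over origin-symmetric convex bodies \(M\), where \(g_M\) is the norm with unit
ball \(M\). If \(M\) has circumradius \(R\), the first term is at least a
positive multiple of \(R^p\). The second is at least
\(\int\chi(|\ip u{e_1}|\max_{\Sph}g_M)\), and \(\max_{\Sph}g_M\geq1/R\). So
\(R\) and \(\max_{\Sph}g_M\) are bounded on sublevel sets, locally uniformly
in \(\mu\), and a minimizer exists.

If \(h_M^p\) is the average of \(h_{M_0}^p\) and \(h_{M_1}^p\), then
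\(g_M^{-p}\) is at least the average of \(g_{M_0}^{-p}\) and \(g_{M_1}^{-p}\).
The function \(t\mapsto\chi(t^{-1/p})\) is decreasing and strictly convex.
Hence the minimizer \(M\) is unique. By compactness, \(g=g_M\) depends
continuously on \(\mu\), from the weak to the uniform topology.

\emph{First variation.}
For small \(|t|\), consider the norm
\[
  g_t(u)=\max_{v\in\Sph}\frac{\ip uv}{(h_M(v)^p+t\Psi(v))^{1/p}}.
\]
Its unit ball \(M_t\) satisfies \(h_{M_t}^p\leq h_M^p+t\Psi\). Therefore
\(\frac1p\int(h_M^p+t\Psi)\diff\mu+\int\chi(g_t)\) is minimal at \(t=0\).
Where \(g\) is differentiable, the maximizing \(v\) at \(t=0\) is unique and
\(v/h_M(v)=\nabla g(u)\). There,
\(\partial_tg_t|_{t=0}=-g\Psi(\nabla g)/p\). The difference quotients are
uniformly bounded, so differentiation gives \eqref{rep}. Taking
\(\Psi=h_M^p\) gives \eqref{Wg}. For \(\mu=\sigma\), uniqueness makes \(g\)
constant on the sphere, and \eqref{rep} shows that the constant is \(1\).

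\emph{Position.}
For traceless symmetric \(H\), let \(F\) and \(f\) belong to the image of
\(\mu\) under \(e^H\). Define a traceless symmetric matrix \(V(H)\) by
requiring, for all traceless symmetric \(H'\),
\[
  \operatorname{tr}(V(H)H')=\int\ip f{H'u}
  =\Bigl(1+\frac ns\Bigr)\int F\ip{H'u}u.
\]
The second equality is an integration by parts. It shows that \(V\) is
continuous and that \(V(H)=0\) if and only if \(F_2=0\).

Let \(H\) have eigenvalues \(a_1\geq\dots\geq a_n\) and orthonormal
eigenvectors \(v_i\). Put \(b_i=\int\ip f{v_i}\ip u{v_i}\). By \eqref{rep},
with positive constants independent of \(H\),
\[
  |b_i|\leq\|\ip f{v_i}\|_p\leq C_1e^{a_i},
  \qquad
  \sum_ib_i=\int F\geq c_1\max_{\Sph}F\geq c_1\|f\|_p\geq c_2e^{a_1}.
\]
Since \(a_1\geq0\) and \(xe^{-x}\leq1\),
\[
  \operatorname{tr}(V(H)H)=a_1\sum_ib_i-\sum_i(a_1-a_i)b_i
  \geq e^{a_1}(c_2a_1-nC_1).
\]
This is positive when \(H\) is large, so \(V\) has a zero by Brouwer's theorem.
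\end{proof}

Set
\[
  c_{n,s}=\frac{1+4(n+2)(n+2s-1)/s^2}{(n+1)(n+3)}.
\]

\begin{lemma}[Multipliers]\label{lem:mult}
For two norms \(g\) and \(\tilde g\),
\[
  (Tf,\tilde f)=F_0\tilde F_0
  +\sum_{\ell\geq2\text{ even}}\tau_\ell\,(F_\ell,\tilde F_\ell),
  \qquad
  \tau_\ell=\frac{t_{\ell-1}}{\ell+n+p-2}
  \left(p+\frac{n+p+2s-2}{s^2}\lambda_\ell\right).
\]
Moreover, \(|\tau_\ell|\leq(2-p)c_{n,s}\) for \(\ell\geq4\).
\end{lemma}

\begin{proof}
The left-hand side is an \(\operatorname O(n)\) invariant bilinear form in
\(F\) and \(\tilde F\), continuous on the Sobolev space \(H^1\). By Schur's
lemma, it is diagonal and scalar on each \(\cH_\ell\). Let \(Y\in\cH_\ell\)
with \(\|Y\|=1\), and put \(N=2\ell+n-2\). From \eqref{split} we get
\(\|\nabla Y\|^2=\ell N\), \(\|Y^+\|^2=(\ell+n-2)/N\), and
\[
  Yu+\frac{\nabla_SY}s=\frac{\ell+n-2+s}{sN}\nabla Y+\frac{s-\ell}sY^+.
\]
Hence
\[
  s^2N\tau_\ell=\ell(\ell+n-2+s)^2t_{\ell-1}+(\ell-s)^2(\ell+n-2)t_{\ell+1}.
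\]
Inserting \eqref{tk} gives the stated formula.

For \(\ell\geq4\), put \(m=\ell+n\). Then
\[
  |\tau_{\ell+2}|
  \leq\frac{\ell-1}{m+1}\frac{\lambda_{\ell+2}}{\lambda_\ell}|\tau_\ell|
  =\frac{\ell+1-2/\ell}{m-1-2/m}|\tau_\ell|\leq|\tau_\ell|.
\]
Finally, with \(a=4(n+2)/s^2\),
\[
  |\tau_4|=(2-p)\,\frac{p+a(n+p+2s-2)}{(n+p)(n+p+2)}.
\]
The fraction equals \(c_{n,s}\) at \(p=1\). It decreases in \(p\), since its
logarithmic derivative is at most \(1/(a(n+p))-1/(n+p+2)<0\).
\end{proof}

Let \(Q\) be the orthogonal projection onto the even harmonics of degree at
least four. We quote the following result in homogeneous form.

\begin{lemma}[Norm estimate {\cite[Section~4]{OAI26}}]\label{lem:OAI}
Let \(s=1\) if \(n=4\), and \(s=2\) if \(n\geq5\). Every norm \(g\) on
\(\R^n\) satisfies
\[
  c_{n,s}\|QF\|^2\leq F_0^2-\|g^{s-1}\|_1^2\|g\|_{-n}^2,
\]
with strict inequality unless \(g\) is constant on the sphere.
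\end{lemma}

\begin{theorem}[Small exponents]\label{thm:small}
Let \(n\geq4\) and \(1<p\leq2\). Then \(r(Z\mu)\geq W(\mu)\) for all
\(\mu\in\cM_p\). Equality implies that \(Z\mu\) is an ellipsoid.
\end{theorem}

\begin{proof}
Choose \(s\) as in Lemma~\ref{lem:OAI}. We first show that
\begin{equation}\label{interp}
  F_0^2-\|g^{s-1}\|_p^2\|g\|_{-n}^2
  \geq\frac1p\left(F_0^2-\|g^{s-1}\|_1^2\|g\|_{-n}^2\right).
\end{equation}
For \(s=1\) this follows from \(\|g\|_1\geq\|g\|_{-n}\). For \(s=2\),
normalize \(\|g\|_{-n}=1\) and put \(\theta=2/p-1\). The H\"older and
arithmetic--geometric mean inequalities give
\(\|g\|_p^2\leq\theta\|g\|_1^2+(1-\theta)F_0\). Also
\(2F_0\leq F_0^2+1\leq F_0^2+\|g\|_1^2\). These two bounds imply
\eqref{interp}.

Put \(\tau=(2-p)c_{n,s}\), so that \(\tau\leq c_{n,s}/p\). If \(g\) represents
\(\mu\), then Lemma~\ref{lem:OAI}, \eqref{interp}, and \eqref{Wg} give
\begin{equation}\label{lorentz}
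  F_0^2-\tau\|QF\|^2\geq W(\mu)^2,
\end{equation}
with strict inequality unless \(g\) is constant on the sphere.

Normalize \(\mu\) so that \(F_2=0\). Let \(L=Z\mu\), and let \(\tilde g\)
represent \(\mu_L\). We use \eqref{rep}, \eqref{incl}, Lemma~\ref{lem:mult},
and \eqref{lorentz} for both measures, together with the inequality
\(x\tilde x-y\tilde y\geq\sqrt{(x^2-y^2)(\tilde x^2-\tilde y^2)}\) for
\(x\geq y\geq0\) and \(\tilde x\geq\tilde y\geq0\). This yields
\[
\begin{aligned}
  r(L)^{n/p}=\|h_L(\tilde f)\|_p\geq(Tf,\tilde f)
  &\geq F_0\tilde F_0-\tau\|QF\|\,\|Q\tilde F\|\\
  &\geq W(\mu)W(\mu_L)\geq W(\mu)\,r(L)^{(n-p)/p}.
\end{aligned}
\]
Thus \(r(L)\geq W(\mu)\). In the case of equality, \(g\) is constant on the
sphere, and \(L\) is a ball by \eqref{rep}.
\end{proof}

\section{Stability for the Classical Projection Body}

Now let \(p=s=1\), and let \(C\) denote constants that depend only on \(n\).
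A body is in minimal surface position if the identity attains the minimum in
the definition of \(\partial(K)\). In this position,
\(\int\ip{Hu}u\diff S_K=0\) for every traceless symmetric \(H\) \cite{Pet61}.

\begin{proposition}[Estimate near the ball]\label{prop:local}
Let \(n\geq3\). If \(K=-K\) is in minimal surface position, has \(r(K)=1\),
and is sufficiently close to \(B^n\) in the Hausdorff metric, then
\(\partial(K)-1\leq C(P_1(K)-1)\).
\end{proposition}

\begin{proof}
Put \(\delta=P_1(K)-1\) and \(\tilde K=\Pi_1K/r(\Pi_1K)\). Let \(g\) and
\(\tilde g\) represent \(\mu_K\) and \(\mu_{\tilde K}\), with no change of
position, and let \(f=\nabla g\) and \(\tilde f=\nabla\tilde g\). We write
\(o(1)\) for quantities that tend to zero as \(K\to B^n\). By
Lemma~\ref{lem:rep}, \(g\) and \(\tilde g\) tend uniformly to \(1\). By
convexity, \(f\) and \(\tilde f\) tend uniformly to \(u\). By \eqref{Wg},
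\(g_0\geq\|g\|_{-n}\geq1\), and the same holds for \(\tilde g\). Finally,
\eqref{rep} and Fubini's theorem give
\begin{equation}\label{pairing}
  1+\delta=\int h_{\Pi_1K}(\tilde f)=\int h_{\Pi_1\tilde K}(f).
\end{equation}
Set
\[
\begin{gathered}
  d=g_0+\tilde g_0-2,\qquad a^2=\|g-1\|^2+\|\tilde g-1\|^2,\\
  b^2=\|f-u\|^2+\|\tilde f-u\|^2=a^2+\|\nabla_Sg\|^2+\|\nabla_S\tilde g\|^2.
\end{gathered}
\]

\emph{The sign test.}
Let \(H\) be traceless and symmetric of norm \(1\), and let
\(Y=\ip{Hu}u\). The position of \(K\) and \eqref{rep} give
\[
  0=\int\frac{\ip{Hf}f}{|f|}
  =\int\bigl(gY+\ip{\nabla_Sg}{\nabla_SY}\bigr)+O(b^2)
  =(1+2n)(g,Y)+O(b^2).
\]
Hence \(\|g_2\|\leq Cb^2\). Since \(\int g^{-n}\leq1\), we have
\(g_0-1\geq\int\Phi(g)\), and likewise for \(\tilde g\). Therefore
\begin{equation}\label{da}
  d\geq\left(\frac{n+1}2-o(1)\right)a^2.
\end{equation}
By \eqref{pairing}, \eqref{incl}, and Lemma~\ref{lem:mult},
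\[
  \delta\geq(Tf,\tilde f)-1\geq d-\frac{c_{n,1}}2a^2-Cab^2.
\]
Here \(c_{n,1}=(2n+3)^2/((n+1)(n+3))<4\leq n+1\). With \eqref{da} and
\(a=o(1)\), this gives
\begin{equation}\label{first}
  a^2\leq d\leq C\delta+o(1)b^2.
\end{equation}

\emph{Tilting the directions.}
For \(0\leq t\leq1/2\), let \(x_t=(1-t)u+tf\) and \(\omega_t=x_t/|x_t|\).
Monotonicity of \(\nabla g\) gives \(|x_t(u)-x_t(v)|\geq|u-v|/2\). The points
\(x_t(u)\) lie on the boundary of the body with support function
\((1-t)|\cdot|+tg\). This body lies between \(\frac12B^n\) and \(2B^n\), so
its radial function is \(C\)-Lipschitz. It follows that
\(|u-v|\leq C|\omega_t(u)-\omega_t(v)|\), and hence
\begin{equation}\label{density}
  \sigma(\omega_t^{-1}E)\leq C\sigma(E)
  \qquad\text{for all Borel sets }E\subseteq\Sph.
\end{equation}
Put \(\omega=\omega_{1/2}\). For \(K\) close to \(B^n\), Taylor expansion gives
\begin{equation}\label{gain}
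  \ip f\omega
  =\frac{g(1+g)+|\nabla_Sg|^2}{\sqrt{(1+g)^2+|\nabla_Sg|^2}}
  \geq g+\frac14|\nabla_Sg|^2.
\end{equation}

\emph{The tilted sign test.}
Write \(T\tilde f=\tilde g_0u+\xi\). By \eqref{tk},
\(|t_k|\leq Ck^{-n/2}\leq Ck^{-3/2}\). Using \eqref{split}, we obtain
\begin{equation}\label{smooth}
  \|\xi\|_{H^1}^2\leq C\sum_{\ell\geq2}\ell\,\|\tilde g_\ell\|^2\leq Cab.
\end{equation}
By \eqref{incl}, \(T\tilde f(\omega)\in\Pi_1\tilde K\). Thus \eqref{pairing}
and \eqref{gain} give
\begin{equation}\label{tilted}
  \delta\geq\int\ip f{T\tilde f(\omega)}-1
  \geq\frac14\|\nabla_Sg\|^2+\int\ip f{\xi(\omega)}.
\end{equation}
The function \(\zeta=\ip u\xi\) has mean \((u,\tilde f)-\tilde g_0=0\).
Therefore
\[
  \int\ip f{\xi(\omega)}
  =\int\ip{f-\omega}{\xi(\omega)}
  +\int\bigl(\zeta(\omega_{1/2})-\zeta(\omega_0)\bigr).
\]
Both \(|f-\omega|\) and \(|\partial_t\omega_t|\) are at most \(C|f-u|\). For
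smooth \(\xi\), we integrate along the curves \(t\mapsto\omega_t\) and apply
the Cauchy--Schwarz inequality and \eqref{density}. This bounds each of the
last two integrals in modulus by \(Cb\|\xi\|_{H^1}\). By \eqref{density}, the
bounds extend to \(\xi\in H^1\). Hence \eqref{smooth} and \eqref{tilted} give
\[
  \delta\geq\frac14\|\nabla_Sg\|^2-Ca^{1/2}b^{3/2}.
\]
This step did not use the position of \(K\), so the same inequality holds with
\(\tilde g\) in place of \(g\). Adding the two and applying Young's
inequality, we get \(b^2\leq C(\delta+a^2)\).

\emph{Conclusion.}
The last bound and \eqref{first} give \(b^2+d\leq C\delta\). Finally,
\[
  \partial(K)=\mu_K(\Sph)=\int\sqrt{g^2+|\nabla_Sg|^2}
  \leq g_0+\|\nabla_Sg\|^2\leq1+d+b^2\leq1+C\delta.\qedhere
\]
\end{proof}

\section{Proof of the Main Result}

\begin{proof}[Proof of \textup{(i)}]
By Theorems~\ref{thm:large} and~\ref{thm:small} and by \eqref{mink},
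\[
  r(\Pi_pK)\geq W(\mu_K)\geq r(K)^{(n-p)/p}.
\]
If \(P_p(K)=1\), then \(\Pi_pK\) is an ellipsoid. Since
\(\Pi_p(SK)=|\det S|^{1/p}S^{-T}\Pi_pK\), we may assume that it is a ball.
Its radius is \(r(K)^{(n-p)/p}\). Integrating \(h_{\Pi_pK}^p\) over the sphere
gives \(\mu_K(\Sph)=r(K)^{n-p}\). This is equality in \eqref{mink} for
\(M=B^n\), so \(K\) is a dilate of \(B^n\). Conversely, origin-centered
ellipsoids give equality by linear invariance.
\end{proof}

\begin{proof}[Proof of \textup{(ii)}]
Let \(Y\in\cH_4\) be zonal with \(\|Y\|=1\), and put
\(q=\lambda_4-n+p=3n+8+p\). If \(h_L=1+\psi\) with \(\psi\) small in \(C^2\),
then
\[
  r(L)^n=1+n\int\psi+\frac n2\int\bigl((n-1)\psi^2-|\nabla_S\psi|^2\bigr)
  +O(\|\psi\|_{C^2}^3).
\]
Suppose that \(h_L^p=a(1+ptmY+R_t)\), where \(a>0\), \(m\in\R\), and \(R_t\)
has mean zero and \(C^2\) norm \(O(t^2)\). The expansion then gives
\begin{equation}\label{second}
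  \log r(L)=\frac1p\log a-\frac12qm^2t^2+O(t^3).
\end{equation}

For small \(|t|\), the equation \(h_{K_t}^p=1+ptY\) defines a smooth
origin-symmetric body of revolution. By \eqref{second},
\(\log r(K_t)=-qt^2/2+O(t^3)\). The density of \(\mu_{K_t}\) with respect to
\(\sigma\) is
\[
  h_{K_t}^{1-p}\det(\nabla_S^2h_{K_t}+h_{K_t}I)=1-qtY+O(t^2),
\]
with the remainder taken in \(C^2\). Since
\(r(K_t)^n=\int(1+ptY)\diff\mu_{K_t}\), the total mass of \(\mu_{K_t}\) is
\(a=1+(p-n/2)qt^2+O(t^3)\). Hence \eqref{second} applies to \(L=\Pi_pK_t\)
with this \(a\) and with
\[
  m=-\frac{(p-2)(3n+8+p)}{(n+p)(n+p+2)}=-1-\frac{(n+4)(p-n-4)}{(n+p)(n+p+2)}.
\]
We obtain
\[
  \log P_p(K_t)=\frac12q(1-m^2)t^2+O(t^3).
\]
For \(p>n+4\), we have \(m<-1\). Thus \(P_p(K_t)<1\) for small \(t\neq0\).
\end{proof}

\begin{proof}[Proof of \textup{(iii)}]
Urysohn's inequality gives \(r(\Pi_1K)\leq\int h_{\Pi_1K}=\mu_K(\Sph)\). In
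minimal surface position, this is the upper bound.

For the lower bound, we use that \(P_1\geq1\), with equality only for
ellipsoids \cite{CFLXX26,OAI26}. Suppose that there are origin-symmetric
bodies \(K_j\) with
\[
  P_1(K_j)-1<\frac1j\bigl(\partial(K_j)-1\bigr).
\]
Place them in minimal surface position with \(r(K_j)=1\). By John's theorem,
\(\partial(K_j)\) is bounded. Hence \(P_1(K_j)\to1\), and a subsequence
converges to a convex body. The limit is an ellipsoid in minimal surface
position, so it is \(B^n\). This contradicts Proposition~\ref{prop:local}.
The lower bound therefore holds for origin-symmetric bodies with some
\(c_n\in(0,1]\).

For general \(K\), let \(K^{\mathrm B}\) be the origin-symmetric body with
surface area measure \((S_K+S_{-K})/2\). The Kneser--S\"uss inequality gives
\(t=(r(K^{\mathrm B})/r(K))^{n-1}\geq1\). The bodies \(K\) and
\(K^{\mathrm B}\) have the same projection body, and their images under any
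invertible linear map have the same surface area. Thus
\(P_1(K)=tP_1(K^{\mathrm B})\) and \(\partial(K)=t\,\partial(K^{\mathrm B})\).
Consequently,
\[
  P_1(K)-1\geq tc_n\bigl(\partial(K^{\mathrm B})-1\bigr)+t-1
  \geq c_n\bigl(\partial(K)-1\bigr).\qedhere
\]
\end{proof}

Theorems~\ref{thm:large} and~\ref{thm:small} apply to arbitrary measures in
\(\cM_p\), so they also yield a functional inequality. Let \(S_{n,p}\) be the
best constant in the Sobolev inequality
\(\|\nabla\varphi\|_{L^p}\geq S_{n,p}\|\varphi\|_{L^{np/(n-p)}}\) on \(\R^n\).

\begin{corollary}[Affine Sobolev inequality]
Let \(n\) and \(p\) be as in \textup{(i)}. For nonzero
\(\varphi\in W^{1,p}(\R^n)\), let \(Z_\varphi\) be the body with support
function \(v\mapsto m_p^{-1/p}\|\partial_v\varphi\|_{L^p}\). Then
\[
  r(Z_\varphi)\geq S_{n,p}\|\varphi\|_{L^{np/(n-p)}},
\]
and the constant is optimal.
\end{corollary}

\begin{proof}
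The image \(\mu\) of Lebesgue measure under \(\nabla\varphi\) belongs to
\(\cM_p\), and \(Z\mu=Z_\varphi\). The anisotropic Sobolev inequality
\cite{AFTL97} states that
\[
  \|h_M(\nabla\varphi)\|_{L^p}\geq S_{n,p}\,r(M)\|\varphi\|_{L^{np/(n-p)}}
\]
for every origin-symmetric convex body \(M\). This bounds \(W(\mu)\) from
below, and the inequality follows. For radial \(\varphi\), we have
\(r(Z_\varphi)=\|\nabla\varphi\|_{L^p}\), which proves optimality.
\end{proof}

Since \(r(Z_\varphi)\leq1/r(Z_\varphi^\circ)\), this strengthens the affine
\(L_p\) Sobolev inequality of Lutwak, Yang, and Zhang \cite{LYZ02} in the
stated range.

\end{document}
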